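\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\tr}{\mathsf T}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
\newtheorem{entry}[theorem]{}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{remintro}[thmintro]{Remark}

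\title{\bf On the Hopf invariant of polynomial maps between spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Hopf invariants of real polynomial maps $S^{2m-1}\to S^m$. Wood showed in 1968 that such a map is constant unless $m$ is a power of $2$. We prove that when $m$ is a power of $2$, every multiple of the Whitehead square has a polynomial representative. This completes the solution, modulo torsion, of Wood's problem of representing homotopy groups of spheres by polynomial maps. The main tool is an approximation theorem for polynomial rotations, which allows one to remove denominators without changing a homotopy class. As a further application, we represent even suspensions of homogeneous maps, and hence the image of $J$ on even-dimensional spheres of large dimension, whenever Wood's obstruction vanishes.
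\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
By a theorem of Serre \cite{Serre}, the only infinite homotopy groups of spheres are $\pi_m(S^m)$ and, for $m$ even, $\pi_{2m-1}(S^m)$. The first is measured by the degree. The second is measured, up to torsion, by the Hopf invariant, which takes the value $\pm2$ on the Whitehead square $[\iota_m,\iota_m]$. For $m=2,4,8$ there are maps of Hopf invariant one, given by quadratic polynomials, and Adams showed that odd values occur for no other $m\geq 2$ \cite{Adams}.

Write $S^n\subset\R^{n+1}$ for the unit sphere. A map $S^n\to S^m$ is \emph{polynomial} if its coordinates are restrictions of real polynomials. Following work of Baum \cite{Baum}, Wood asked which homotopy classes contain such a map, and he found an obstruction: if there is a power of $2$ in the interval $(m,n]$, then every polynomial map $S^n\to S^m$ is constant \cite[Theorem 2]{Wood}. We call a pair $(n,m)$ with $n\geq m\geq 2$ \emph{admissible} if there is no such power of $2$.

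The problem changes character if one allows denominators without real zeros (see \cite{BK,Banecki}) or complex coefficients. In the complex case, Asok, Bachmann and Hopkins have shown that every class is represented by a morphism of affine quadrics \cite[Theorem 3]{ABH}. Such morphisms need not preserve real points, and neither variant sees Wood's obstruction.

For real polynomial maps, the case $n=m$ is now understood. Every degree occurs, by Wood \cite[Theorem 1]{Wood} for $m$ odd, and by Turiel \cite{Turiel} and Qian--Tang \cite[Theorem 1.1]{QT} for $m$ even. The other infinite groups lie at the very edge of Wood's range, since $(2m-1,m)$ is admissible exactly when $m$ is a power of $2$. To our knowledge, no polynomial map of non-zero Hopf invariant was known for any $m>8$. For $m=16$ one obtains non-constant maps by composing quadratic ones, but these factor through a sphere of intermediate dimension and so have Hopf invariant zero. For $m\geq32$ even the existence of a non-constant map appears to have been open; see \cite{Yiu} for quadratic maps and \cite{CL} for the general question. Our main result treats all $m$.

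\begin{thmintro}[See Theorem~\ref{thm:hopf}]\label{intro:hopf}
Assume $m\geq2$. The set of Hopf invariants of polynomial maps $S^{2m-1}\to S^m$ is
\[
\begin{cases}
\Z&\text{if } m=2,4,8,\\
2\Z&\text{if $m\geq 16$ is a power of $2$},\\
\{0\}&\text{otherwise.}
\end{cases}
\]
If $m$ is a power of $2$, then every multiple of $[\iota_m,\iota_m]$ has a polynomial representative.
\end{thmintro}

Together with the results on degrees, this answers Wood's question modulo torsion.

\begin{corintro}[See Corollary~\ref{cor:torsion}]
Assume $n\geq m\geq2$. The classes in $\pi_n(S^m)$ that have polynomial representatives contain a subgroup of finite index, except when $n=2m-1$ and $m$ is even but not a power of $2$. In the exceptional case only the zero class is represented.
\end{corintro}

\subsection*{Applications}
Restricting the maps of Theorem~\ref{intro:hopf} to great spheres shows that there is a non-constant polynomial map $S^n\to S^m$ for every admissible pair, which is the question raised in \cite{CL}. The method also produces torsion classes. Wood's theorem shows that polynomial representability is not preserved by suspension. For homogeneous maps, and under a parity condition, his obstruction is the only one.

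\begin{thmintro}[See Theorem~\ref{thm:suspension}]\label{intro:suspension}
Suppose $f:S^d\to S^k$ is given by homogeneous polynomials of a common even degree. Suppose $j\geq1$, the pair $(d+j,k+j)$ is admissible, and $k+j\geq4$. If $j$ is even or $k$ is odd, then the $j$-fold suspension of $f$ is homotopic to a polynomial map.
\end{thmintro}

In particular, in a fixed stem $r$ and for all large even $m$, the whole image of $J$ in $\pi_{m+r}(S^m)$ is polynomial whenever $(m+r,m)$ is admissible (Corollary~\ref{cor:J}).

\begin{remintro}
We do not determine which torsion classes are polynomial in general. We also do not treat Theorem~\ref{intro:suspension} when $j$ is odd and $k$ is even.
\end{remintro}

\subsection*{Overview of the proof}
It is easy to represent the Whitehead square by a rational map whose denominator is a polynomial $s(t)$ without real roots, where $t$ is the sum of the squares of half of the coordinates. We multiply this map by a null-homotopic rational rotation that has the same poles. The rotation is found by an argument of strong approximation type (compare \cite[Chapter 7]{PR}), in three stages.

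First, we construct one non-trivial polynomial rotation that is congruent to the identity modulo a prescribed power of $s$ (Theorem~\ref{thm:congruence}). This is the only place where admissibility enters. Pfister's identities \cite{Pfister} give families of rational rotations whose poles have bounded order, except along a single divisor. We order the divisors so that the poles of each family can be cancelled by the congruences of the others, and take an iterated commutator. The use of commutators to clear denominators is familiar from the localization methods of unstable $K$-theory \cite{Bak}. The one-variable factorizations that we use go back to \cite{Wood,Turiel}.

Second, we show that this one element generates enough. Null-homotopic rotations with denominators powers of $s$ approximate every element of the principal congruence subgroup over the $s$-adic completion (Theorem~\ref{thm:density}). The argument studies the ring generated by the matrix coefficients of the adjoint action. It is an algebraic counterpart of the proofs of smooth density in \cite[Proposition 3.5.3]{PS} and \cite[\S5]{QT}.

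Third, we observe that each pole of our rational map is produced by an element of a copy of $\SL_2$ over a field of Laurent series. This $\SL_2$ is generated by unipotent elements that can be conjugated into the congruence subgroup. The poles can therefore be removed (Theorem~\ref{thm:removal}).

\subsection*{Notation and conventions}
We write
\[
A=A_n=\R[X_0,\dots,X_n]/(X_0^2+\dots+X_n^2-1)
\]
and $K$ for its fraction field. The ring $A$ is a regular domain, $S^n$ is Zariski dense in its spectrum, and every non-constant element of $K$ is transcendental over $\R$. Over any $\R$-algebra, $\langle v,w\rangle$ denotes the standard bilinear form and $|v|^2=\langle v,v\rangle$. Thus a polynomial map $S^n\to S^m$ is a vector $v\in A^{m+1}$ with $|v|^2=1$. If $|f|^2=1$, then $r_f=1-2ff^{\tr}$ is the associated reflection.

We set $G=\SO_{m+1}$ and $\g=\mathfrak{so}_{m+1}(\R)$, and call the elements of $G(\R)$ \emph{constant}. A \emph{splitting} is a decomposition $\R^{n+1}=\R^p\oplus\R^q$ of the coordinates with $p,q\geq1$. Given a splitting, we write points as $(x,y)$ and set
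\[
t=|x|^2=1-|y|^2\in A.
\]
On an even-dimensional Euclidean space we fix an orthogonal complex structure $I$, and put $(\beta_1+i\beta_2)v=\beta_1v+\beta_2Iv$. For a polynomial or rational function $\beta=\beta_1+i\beta_2$ in one variable, with $\beta_1,\beta_2$ real, we write $\bar\beta=\beta_1-i\beta_2$ and $|\beta|^2=\beta\bar\beta$. A real polynomial in one variable that is positive on $\R$ equals $|\beta|^2$ for some complex polynomial $\beta$ without real zeros.

\section{Congruence subgroups of polynomial rotations}\label{s:congruence}
In this section and the next, $(n,m)$ is admissible and $m\geq4$. We write $N$ for the power of $2$ with
\[
4\leq N\leq m\leq n\leq 2N-1.
\]
We first construct rational rotations with controlled poles (Lemma~\ref{lem:rotation}). We then explain how to combine them (Proposition~\ref{prop:clearing}), and deduce that certain congruence subgroups of $G(A)$ are non-trivial (Theorem~\ref{thm:congruence}).

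\subsection{Rational rotations}
\begin{entry}[Valuations]
Let $\p$ be a height one prime of $A$, with valuation $\nu_\p$. For a vector or matrix $g$ over $K$, write $\nu_\p(g)$ for the least valuation of an entry, and $\ell_\p(g)=\max(0,-\nu_\p(g))$ for its pole order. We have $\nu_\p(gh)\geq\nu_\p(g)+\nu_\p(h)$. Multiplication by a constant rotation does not change $\nu_\p$. If $g$ is orthogonal, then $\nu_\p(g^{-1})=\nu_\p(g)$ and $\nu_\p(g^{-1}-1)=\nu_\p(g-1)$. Since $A$ is normal, integrality and divisibility in $A$ can be checked at these primes.
\end{entry}

\begin{lem}\label{lem:simple}
Assume $l\geq5$ and $g,h\in\SO_l(K)$ are not scalar. Then there is $k\in\SO_l(\R)$ such that $[g,khk^{-1}]$ is not scalar.
\end{lem}

\begin{proof}
Suppose not. The group $\SO_l(\R)$ is Zariski dense in $\SO_l(\overline K)$. Hence, in $\mathrm{PSO}_l(\overline K)$, the image of $g$ commutes with every conjugate of the image of $h$. These conjugates generate the group, because it is simple. Its center is trivial, so $g$ is scalar, a contradiction.
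\end{proof}

By a \emph{dyadic block} of an ordered set with $2^e$ elements we mean a subset obtained by repeated halving. The whole set is a dyadic block. Every other block $T$ has a \emph{sibling} $T'$ of the same size, such that $T\cup T'$ is a block.

\begin{lem}[Pfister]\label{lem:pfister}
Let $z\in A^{2^e}$ have non-zero entries, and put $Q_T=\sum_{i\in T}z_i^2$. There is a square matrix $P$ of size $2^e$ such that $P^{\tr}P=|z|^2\cdot1$, and whose entries become elements of $A$ after multiplication by a product of powers of the $Q_T$, with $T$ a proper dyadic block.
\end{lem}

\begin{proof}
For $e=0$ take $P=(z_1)$. Suppose $P_1$ and $P_2$ are such matrices for the two halves of $z$, and let $Q_2$ be the sum of the squares in the second half. Then take
\[
P=\begin{pmatrix}P_1&-P_2^{\tr}\\ P_2&Q_2^{-1}P_2P_1^{\tr}P_2^{\tr}\end{pmatrix}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:rotation}
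Suppose $u\in K$ is non-constant, $v\in K^N$ satisfies $|v|^2=u(1-u)$, and $h\in\R[U]$ is non-zero. There is $g\neq1$ in $\SO_{N+1}(K)$, with entries in $\R[u,v_1,\dots,v_N]$, such that
\[
\nu_\p(g-1)\geq\nu_\p(h(u))-2\ell_\p(v)
\]
for every $\p$ with $\nu_\p(u)\geq0$. In particular, $\ell_\p(g)\leq2\ell_\p(v)$ for such $\p$.
\end{lem}

\begin{proof}
The polynomial $U(1-U)h^2$ is bounded above on $\R$. For small $\epsilon>0$ we may therefore write
\[
\epsilon\bigl(2-\epsilon U(1-U)h^2\bigr)=|\beta|^2,\qquad\beta\in\C[U].
\]
Write $K^{N+1}=Ke_0\oplus K^N$ and set
\[
z=-\epsilon u(1-u)h(u)\,e_0+\beta(u)v,\qquad f=e_0+h(u)z.
\]
Then $|f|^2=1$. Also $f\neq\pm e_0$, because the $K^N$-component of $f$ has norm $h(u)^2|\beta|^2(u)\,u(1-u)\neq0$. Hence $g=r_fr_{e_0}$ is not the identity. The estimate follows from
\[
g-1=-2h(u)\bigl(ze_0^{\tr}+e_0z^{\tr}+h(u)zz^{\tr}\bigr)r_{e_0}.\qedhere
\]
\end{proof}

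The point of this lemma is that, away from the poles of $u$, the bound on the poles of $g$ does not depend on $h$.

\subsection{Clearing denominators}
\begin{proposition}\label{prop:clearing}
Let $q_1,\dots,q_r\in A$ be non-zero. Put $\delta=q_1\cdots q_r$ and $\delta_i=q_{i+1}\cdots q_r$, so that $\delta_r=1$. Suppose that for each $i$ we are given a non-constant $u_i\in A[1/\delta_i]$, a vector $v_i\in A[1/\delta]^N$, and a non-zero $h_i\in\R[U]$, such that
\[
|v_i|^2=u_i(1-u_i)\qquad\text{and}\qquad h_i(u_i)\in q_iA[1/\delta_i].
\]
Then there is $\gamma\neq1$ in $\SO_{N+1}(A)$ with $\gamma\equiv1\pmod\delta$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the finite set of height one primes containing $\delta$. For $\p\in\mathcal P$, let $i(\p)$ be the largest index $i$ with $q_i\in\p$. Choose $c\geq0$ with $2\ell_\p(v_j)\leq c$ for all $j$ and all $\p\in\mathcal P$.

Apply Lemma~\ref{lem:rotation} to $(u_j,v_j,h_j^{M_j})$, where the positive integers $M_j$ are still to be chosen. This gives $g_j\neq1$ in $\SO_{N+1}(A[1/\delta])$. Fix $\p\in\mathcal P$ and put $i=i(\p)$. For $j\geq i$ we have $\delta_j\notin\p$, so $u_j$ is integral at $\p$. Moreover $\nu_\p(h_i(u_i))\geq1$. Consequently
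\[
\ell_\p(g_j)\leq c\quad(j\geq i),\qquad\nu_\p(g_i-1)\geq M_i-c,
\]
whatever the values of the $M_j$. We may therefore choose $M_1,g_1,M_2,g_2,\dots$ in this order, so that for every $\p\in\mathcal P$ with $i(\p)=i$,
\[
\nu_\p(g_i-1)\geq\nu_\p(\delta)+4^r\max\bigl(c,\ell_\p(g_1),\dots,\ell_\p(g_{i-1})\bigr).
\tag{$*$}
\]
The maximum in $(*)$ bounds $\ell_\p(g_j)$ for every $j$.

Set $\gamma_1=g_1$ and $\gamma_j=[\gamma_{j-1},k_jg_jk_j^{-1}]$ for $j\geq2$. Since $N+1$ is odd, the only scalar in $\SO_{N+1}$ is $1$. By Lemma~\ref{lem:simple} we can choose the constant rotations $k_j$ so that $\gamma=\gamma_r\neq1$.

The element $\gamma$ is a product of at most $4^r$ factors, each a constant conjugate of some $g_j^{\pm1}$. For any fixed $i$, this product becomes $1$ when all the factors involving $g_i$ are replaced by $1$. Take $i=i(\p)$ and make these replacements one at a time. This writes $\gamma-1$ as a sum of products, in each of which one factor is a constant conjugate of $g_i^{\pm1}-1$ and the others are constant conjugates of elements $g_j^{\pm1}$. By $(*)$ we get $\nu_\p(\gamma-1)\geq\nu_\p(\delta)$. At primes outside $\mathcal P$ all the $g_j$ are integral. Thus $\gamma-1$ has entries in $\delta A$.
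\end{proof}

\subsection{Existence of congruence elements}
\begin{theorem}\label{thm:congruence}
For every splitting and every non-zero $s\in\R[t]$, there is a non-scalar $\gamma\in G(A)$ with $\gamma\equiv1\pmod s$.
\end{theorem}

\begin{proof}
\noindent{\bf Step 1.} (Reduction to the extreme case) Exchanging $x$ and $y$ replaces $t$ by $1-t$. Since $p+q\leq2N$, we may assume $p\leq N$.

It suffices to treat $n=2N-1$ and $m=N$, with the splitting $\R^p\oplus\R^{2N-p}$. Indeed, a solution $\gamma$ in that case differs from $1$ at some real point. After an orthogonal change of the variables $y$, which fixes $t$, this point lies in $\R^p\oplus\R^q$. We then restrict $\gamma$ to $S^n$ and use the inclusion $\SO_{N+1}\subset G$.

\medskip\noindent{\bf Step 2.} (A chain of quadratic forms) On the sphere, $1+t$ equals the positive diagonal quadratic form $2|x|^2+|y|^2$. The indicator vectors of the $N$-element subsets of the $2N$ coordinates span $\R^{2N}$. Express the vector of logarithms of the coefficients of $2|x|^2+|y|^2$ in terms of them. This gives positive diagonal forms
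\[
Q_0=\textstyle\sum X_i^2=1,\quad Q_1,\quad\dots,\quad Q_l=1+t,
\]
where $Q_j$ is obtained from $Q_{j-1}$ by multiplying the coefficients indexed by an $N$-element set $S_j$ by a number $\lambda_j>0$.

For a set $T$ of coordinates, let $Q_{j-1,T}$ be the corresponding partial sum of $Q_{j-1}$. Write it as $|z_T|^2$, where the entries of $z_T$ are positive multiples of the coordinates in $T$. Order each $S_j$. For a dyadic block $T$ of $S_j$, let $T'$ be its sibling if $T\neq S_j$, and the complement of $S_j$ if $T=S_j$. In both cases $|T'|=|T|\leq N$.

Let $P$ be the matrix that Lemma~\ref{lem:pfister} attaches to $z_T$, and put
\[
u_{j,T}=\frac{Q_{j-1,T}}{Q_{j-1,T\cup T'}},\qquad v_{j,T}=\frac{Pz_{T'}}{Q_{j-1,T\cup T'}}.
\]
We regard $v_{j,T}$ as an element of $K^N$ by appending zeros. Then $u_{j,T}$ is non-constant and $|v_{j,T}|^2=u_{j,T}(1-u_{j,T})$.

\medskip\noindent{\bf Step 3.} (Ordering the denominators) We apply Proposition~\ref{prop:clearing} to the following list of elements $q_i$, in the order given.
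\begin{enumerate}[noitemsep]
\item The element $s$. We take $u=t/(1+t)$, and $v=x/(1+t)\in K^p\subset K^N$, and $h=(1-U)^{\deg s}s(U/(1-U))$. Then $h(u)=s(t)/Q_l^{\deg s}$.
\item The elements $Q_{j-1,T}$, for $1\leq j\leq l$ and $T$ a dyadic block of $S_j$, arranged by increasing $|T|$. We take $u=u_{j,T}$, $v=v_{j,T}$ and $h=U$.
\item The elements $Q_l,Q_{l-1},\dots,Q_1$. For $Q_j$ we take $u=u_{j,S_j}$, $v=v_{j,S_j}$ and $h=1+(\lambda_j-1)U$. Then $h(u)=Q_j/Q_{j-1}$.
\end{enumerate}
The displayed denominator of $u$ is $Q_l$ in (1), $Q_{j-1,T\cup T'}$ in (2), and $Q_{j-1}$ in (3). In each case it either occurs later in the list or is $Q_0=1$. Moreover, $h(u)$ is the listed element divided by a power of this denominator. By Lemma~\ref{lem:pfister}, the denominators of $v$ are products of members of the list. The hypotheses of Proposition~\ref{prop:clearing} therefore hold, and we obtain $\gamma$.
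\end{proof}

\section{Approximation and the removal of poles}
We keep the assumptions of Section~\ref{s:congruence}. We first show that the adjoint action of $G(A)$ is as large as possible (Proposition~\ref{prop:adjoint}). We use this to prove the approximation theorem (Theorem~\ref{thm:density}), and then deduce the criterion from which all our applications follow (Theorem~\ref{thm:removal}).

\subsection{Coefficients of the adjoint action}
\begin{proposition}\label{prop:adjoint}
The additive subgroup of $\End_\R(\g)\otimes A$ generated by $\Ad G(A)$ is all of $\End_\R(\g)\otimes A$.
\end{proposition}

\begin{proof}
Call this subgroup $\mathcal R$; it is a subring. If $\xi\in\g$ generates the rotations of a coordinate plane, then
\[
\Ad(\exp\theta\xi)-\Ad(\exp(-\theta\xi))=2\sin\theta\,\ad\xi.
\]
Hence $\mathcal R\supset\ad\g$. Since $m+1\geq5$, the adjoint representation is absolutely irreducible, so $\mathcal R\supset\End_\R(\g)$ by Burnside's theorem. It follows that $\mathcal R=\End_\R(\g)\otimes A'$ for an $\R$-subalgebra $A'\subset A$. This subalgebra is stable under the action of $\OO(n+1)$ on the sphere.

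We claim that $A'$ does not consist of even functions. Apply Theorem~\ref{thm:congruence} with $t=X_0^2$ to get a non-scalar $\gamma\equiv1$ modulo $(1+X_0^2)^2$. Let $\rho\in G(K)$ be the rotation of a fixed plane by the complex number
\[
\frac{1+iX_0}{1-iX_0}=\frac{(1+iX_0)^2}{1+X_0^2}.
\]
For every constant conjugate $\gamma'$ of $\gamma$, both $\gamma'$ and $\rho\gamma'\rho^{-1}$ lie in $G(A)$. The antipodal map takes $\rho$ to $\rho^{-1}$. If $A'$ consisted of even functions, we would therefore have $\Ad(\rho\gamma'\rho^{-1})=\Ad(\rho^{-1}\gamma'\rho)$. Then $[\rho^2,\gamma']$ would be scalar for every $\gamma'$, contradicting Lemma~\ref{lem:simple}.

Write $A=\bigoplus_kH_k$, where $H_k$ is the space of spherical harmonics of degree $k$. These spaces are irreducible, pairwise non-isomorphic and $L^2$-orthogonal. Thus $A'$ is a sum of some of them, and by the claim it contains $H_k$ for some odd $k$.

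Put $\omega=X_0+iX_1$. The real and imaginary parts of $\omega^k$ lie in $H_k$, so $|\omega|^{2k}\in A'$. The function $|\omega|^2$ is non-constant, and subtracting its mean gives an element of $H_2$. This element has positive inner product with $|\omega|^{2k}$, because $|\omega|^{2k}$ is a strictly increasing function of $|\omega|^2$. Hence $H_2\subset A'$, and so $A'$ contains all even functions in $A$. It then contains $\operatorname{Re}(\omega^k\bar\omega^{k-1})=X_0|\omega|^{2k-2}$, whose inner product with $X_0$ is positive. Hence $H_1\subset A'$ and $A'=A$.
\end{proof}

\subsection{The approximation theorem}
\begin{entry}[Completions]\label{par:completion}
Fix a splitting and a non-constant squarefree $s\in\R[t]$ without real roots. Let $\zeta_1,\dots,\zeta_d$ be its roots in the upper half plane, and put $\pi_a=t-\zeta_a$. The $s$-adic completion of $\R[t]$ is $\prod_a\C[[\pi_a]]$. Accordingly
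\[
\hat A=\lim_jA/s^j=\prod_a\hat A_a,\qquad A/s=\prod_aB_a,
\]
where $\hat A_a$ is the $\pi_a$-adic completion of $A\otimes\C$, and $B_a=\hat A_a/\pi_a$.

The ring $B_a$ is the coordinate ring of the smooth complex variety
\[
\{|x|^2=\zeta_a,\ |y|^2=1-\zeta_a\},
\]
on which $\OO_p(\C)\times\OO_q(\C)$ acts transitively. The compact group $\OO(p)\times\OO(q)$ is Zariski dense in this group. Therefore the only ideals of $B_a$ stable under $\OO(p)\times\OO(q)$ are $0$ and $B_a$.

The maps $A\to\hat A_a$ are injective, and $s$ is a non-zero-divisor in $\hat A$. Since $A/s^j=\hat A/s^j$, we have
\[
A=A[1/s]\cap\hat A\quad\text{inside }\hat A[1/s].
\]
\end{entry}

\begin{entry}[The groups]
We give $G(\hat A[1/s])$ the $s$-adic topology. The subgroups
\[
G_j=\{g\in G(\hat A):g\equiv1\bmod s^j\},\qquad j\geq1,
\]
form a basis of open neighborhoods of $1$. Each $g\in G_j$ is uniquely of the form $\exp(s^j\xi)$ with $\xi\in\g\otimes\hat A$. Reducing $\xi$ modulo $s$ identifies $G_j/G_{j+1}$ with $\g\otimes A/s$.

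Since $s$ has no real roots, every element of $\Lambda=G(A[1/s])$ defines a smooth map $S^n\to\SO(m+1)$. The null-homotopic elements form a normal subgroup $\Lambda^0\subset\Lambda$. We write $\overline{\Lambda^0}$ for its closure in $G(\hat A[1/s])$. This closure is a subgroup normalized by $\Lambda$.
\end{entry}

\begin{theorem}\label{thm:density}
The group $\overline{\Lambda^0}$ contains $G_1$.
\end{theorem}

\begin{proof}
Let $L_j\subset\g\otimes A/s$ be the image of $\Lambda^0\cap G_j$. By successive approximation, it suffices to prove that $L_j=\g\otimes A/s$ for all $j\geq1$.

\medskip\noindent{\bf Step 1.} (Reduction to non-vanishing) The subgroup $L_j$ is stable under $\Ad G(A)$. By Proposition~\ref{prop:adjoint}, it equals $\g\otimes\mathfrak a_j$ for an ideal $\mathfrak a_j\subset A/s$. Precomposition with $\OO(p)\times\OO(q)$ fixes $s$ and preserves $\Lambda^0$, so this ideal is invariant. By Paragraph~\ref{par:completion}, it is a product of some of the $B_a$. Thus it suffices to find, for each $a$, an element of $L_j$ whose $B_a$-component is non-zero.

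\medskip\noindent{\bf Step 2.} (An element of high order) Theorem~\ref{thm:congruence} gives a non-scalar element of $G(A)\cap G_{j+1}$. Replace it by its commutator with a suitable constant rotation, using Lemma~\ref{lem:simple}. Since $\SO(m+1)$ is connected, such a commutator is null-homotopic. We obtain $\gamma\neq1$ in $\Lambda^0\cap G_{j+1}$. The image of $\gamma$ in $G(\hat A_a)$ is not $1$. It therefore has the form
\[
\exp(\pi_a^e\xi),\qquad\xi\in\g\otimes\hat A_a,\quad\xi\not\equiv0\pmod{\pi_a},
\]
with $e\geq j+1$. We call $e$ the order of $\gamma$ at $\zeta_a$.

\medskip\noindent{\bf Step 3.} (Lowering the order) Let $\lambda\in\Lambda$ be the rotation of a fixed coordinate plane by $z=(t-\zeta_a)/(t-\bar\zeta_a)$. It lies in $G(\hat A_b)$ for $b\neq a$. Over $\hat A_a[1/s]$, the operator $\Ad\lambda$ has eigenvalues $z,1,z^{-1}$ on a constant decomposition
\[
\g\otimes\C=\g_+\oplus\g_0\oplus\g_-,
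\]
and $z$ is $\pi_a$ times a unit.

By irreducibility, the intersection of all constant conjugates of $\g_+\oplus\g_0$ is zero. After conjugating $\gamma$ by a constant rotation, we may therefore assume that $\xi$ modulo $\pi_a$ has non-zero component in $\g_-\otimes_\C B_a$. Since $e\geq2$, the element $\lambda\gamma\lambda^{-1}\in\Lambda^0$, whose $a$-component is $\exp(\pi_a^e\Ad(\lambda)\xi)$, has order exactly $e-1$ at $\zeta_a$. Its orders at the other roots are those of $\gamma$.

Repeating this $e-j$ times gives an element of $\Lambda^0\cap G_j$ of order exactly $j$ at $\zeta_a$, as required.
\end{proof}

\subsection{Removing poles}
\begin{theorem}\label{thm:removal}
Assume $(n,m)$ is admissible and $m\geq4$, and fix a splitting. Let $v,w,w'\in A^{m+1}$ be pairwise orthogonal, with
\[
|v|^2=E(t),\qquad|w|^2=|w'|^2=F(t),
\]
where $E$ and $F$ are non-zero real polynomials having only real roots. Suppose $c_0,c_1,c_2\in\R(t)$ have no real poles and
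\[
\varphi=c_0v+c_1w+c_2w'
\]
satisfies $|\varphi|^2=1$. Then $\varphi:S^n\to S^m$ is homotopic to a polynomial map.
\end{theorem}

\begin{proof}
We may assume that some $c_i$ is not a polynomial.

\medskip\noindent{\bf Step 1.} (Choice of the denominator) Let $\zeta$ be a pole of some $c_i$ in the upper half plane. As $F(\zeta)\neq0$, we can choose $\alpha\in\C[t]$ with
\[
\alpha\equiv1\pmod F,\qquad\alpha(\zeta)=0,\qquad\alpha(\bar\zeta)\neq0.
\]
The function $z=\alpha/\bar\alpha=z_1+iz_2$ vanishes at $\zeta$, has modulus one on $\R$, and is congruent to $1$ modulo $F$. Hence $(z_1-1)/F$ and $z_2/F$ have no real poles. The rotation by $z$ in the plane spanned by $w$ and $w'$ is
\[
\mu_\zeta=1+\frac{z_1-1}{F}\,(ww^{\tr}+w'w'^{\tr})+\frac{z_2}{F}\,(w'w^{\tr}-ww'^{\tr}).
\]
Choose $s$ as in Paragraph~\ref{par:completion} so that its roots include all poles of the $c_i$ and of these finitely many coefficient functions. Then $\varphi\in A[1/s]^{m+1}$ and each $\mu_\zeta$ lies in $\Lambda$.

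\medskip\noindent{\bf Step 2.} (A local copy of $\SL_2$) Let $\zeta=\zeta_a$ be one of the poles in Step 1, and put $k=\C((\pi_a))$. The functions $E$ and $F$ are squares of units in $\C[[\pi_a]]$. Let $W$ be the ternary quadratic space over $k$ with basis $v,w,w'$. The span of these vectors is an orthogonal direct summand of $\hat A_a^{m+1}$. Extension by the identity therefore gives a continuous homomorphism
\[
\iota:\SO(W)\longrightarrow G(\hat A_a[1/s])\subset G(\hat A[1/s]),
\]
with trivial components at the other roots.

Identify $W$ with the space of traceless $2\times2$ matrices with the form $-\det$, so that $v/\sqrt E$ corresponds to $\operatorname{diag}(1,-1)$ and $w\pm iw'$ to multiples of the two off-diagonal matrix units. Then $\SO(W)=\mathrm{PGL}_2(k)$, and the $a$-component of $\mu_\zeta$ is the image under $\iota$ of $\operatorname{diag}(z,1)^{\pm1}$.

Since $z$ vanishes at $\zeta$, conjugation by $\mu_\zeta$ or by its inverse contracts each of the two triangular unipotent subgroups to the identity. So if $g$ belongs to either subgroup, then $\mu_\zeta^{l}\iota(g)\mu_\zeta^{-l}\in G_1$ for some $l\in\Z$. By Theorem~\ref{thm:density}, and because $\Lambda$ normalizes $\overline{\Lambda^0}$, we get $\iota(g)\in\overline{\Lambda^0}$. These two subgroups generate $\SL_2(k)$, so the image of $\SL_2(k)$ lies in $\overline{\Lambda^0}$.

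\medskip\noindent{\bf Step 3.} (Removing the poles formally) The unit vectors of $W$ are the matrices with eigenvalues $1$ and $-1$. The group $\mathrm{GL}_2(k)$ acts transitively on them. So does $\SL_2(k)$, because the centralizer of $\operatorname{diag}(1,-1)$ contains elements of every non-zero determinant. Thus there is $g_a\in\SL_2(k)$ such that $\iota(g_a)^{-1}\varphi$ has $a$-component $v/\sqrt E\in\hat A_a^{m+1}$.

At the roots of $s$ that are not poles of any $c_i$, the vector $\varphi$ is already integral. The product $g\in\overline{\Lambda^0}$ of the elements $\iota(g_a)$ therefore satisfies $g^{-1}\varphi\in\hat A^{m+1}$.

\medskip\noindent{\bf Step 4.} (Approximation) Since $G(\hat A)$ is open, there is $\gamma\in\Lambda^0$ with $\gamma^{-1}g\in G(\hat A)$. Then
\[
\gamma^{-1}\varphi=(\gamma^{-1}g)(g^{-1}\varphi)\in A[1/s]^{m+1}\cap\hat A^{m+1}=A^{m+1}.
\]
This is a polynomial map to $S^m$. It is homotopic to $\varphi$ because $\gamma$ is null-homotopic.
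\end{proof}

\section{Applications}
In this section we write down rational maps to which Theorem~\ref{thm:removal} applies, and prove the results stated in the introduction. Given a splitting, we write real points of $S^n$ as $(\sqrt t\,\hat x,\sqrt{1-t}\,\hat y)$ with $\hat x\in S^{p-1}$ and $\hat y\in S^{q-1}$.

\subsection{Hopf constructions and the Hopf invariant}
The Hopf construction on a map $\mu:S^{p-1}\times S^{q-1}\to S^{m-1}$ is the map $S^{p+q-1}\to S^m$ given by
\[
(\sqrt t\,\hat x,\sqrt{1-t}\,\hat y)\longmapsto\bigl(1-2t,\ 2\sqrt{t(1-t)}\,\mu(\hat x,\hat y)\bigr).
\]

\begin{proposition}\label{prop:hopfconstruction}
Assume $m\geq4$ is even and $(p+q-1,m)$ is admissible. Suppose $\mu$ is the restriction of a polynomial map $w:\R^p\times\R^q\to\R^m$ that is homogeneous of even degree $e\geq2$ in $x$ and of degree $f\geq1$ in $y$. Then the Hopf construction on $\mu$ is homotopic to a polynomial map.
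\end{proposition}

\begin{proof}
By homogeneity, $|w|^2=t^e(1-t)^f$. The polynomial
\[
S=(1-t)^f+t^e(1+t^2)^f
\]
is positive on $\R$. Indeed, for $t\leq1$ its two terms are non-negative with no common zero, and for $t>1$ the second exceeds the absolute value of the first. Put
\[
c=\frac{(1-t)^f-t^e(1+t^2)^f}{S},\qquad\beta=\frac{2(1+it)^f}{S},\qquad\varphi=(c,\ \beta w).
\]
Then $c^2+|\beta|^2t^e(1-t)^f=1$. Theorem~\ref{thm:removal}, applied to the vectors $(1,0)$, $(0,w)$ and $(0,Iw)$, shows that $\varphi$ is homotopic to a polynomial map.

On real points, $\varphi=(c,\sqrt{1-c^2}\,e^{i\theta(t)}\mu(\hat x,\hat y))$, where $\theta$ is continuous on $[0,1]$, $c(0)=1$ and $c(1)=-1$. Deforming $\theta$ linearly to $0$ and $c$ linearly to $1-2t$ gives a homotopy to the Hopf construction.
\end{proof}

\begin{theorem}\label{thm:hopf}
Assume $m\geq2$. The Hopf invariants of polynomial maps $S^{2m-1}\to S^m$ form the set $\Z$ if $m=2,4,8$, the set $2\Z$ if $m\geq16$ is a power of $2$, and the set $\{0\}$ otherwise. If $m$ is a power of $2$, then every multiple of $[\iota_m,\iota_m]$ has a polynomial representative.
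\end{theorem}

\begin{proof}
If $m$ is not a power of $2$, then $(m,2m-1]$ contains a power of $2$, and all polynomial maps are constant \cite[Theorem 2]{Wood}.

The sphere $S^{2m-1}$ has polynomial self-maps of every degree \cite[Theorem 1]{Wood}. By precomposition, every multiple of a polynomial class is polynomial. For $m=2,4,8$ the quadratic Hopf maps therefore give every Hopf invariant. For $m=2$ they give all of $\pi_3(S^2)$.

Now let $m\geq4$ be a power of $2$. Apply Proposition~\ref{prop:hopfconstruction} with $p=q=m$ and
\[
w(x,y)=|x|^2y-2\langle x,y\rangle x,\qquad\mu(\hat x,\hat y)=r_{\hat x}(\hat y).
\]
The map $\mu$ has degree $-1$ in $\hat y$. Since $m$ is even, it has degree $\pm2$ in $\hat x$. The Hopf invariant of a Hopf construction is, up to sign, the product of these two degrees \cite[Lemma I.5.3]{SE}. We obtain a polynomial map of Hopf invariant $\pm2$, and hence polynomial maps of every even Hopf invariant. For $m\geq16$ there are no others \cite{Adams}.

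Finally, for a fixed unit vector $e_1$, the map $\hat x\mapsto r_{\hat x}r_{e_1}$ is a characteristic map of the tangent bundle of $S^m$ \cite[\S23]{Steenrod}. Its image under the $J$-homomorphism is $\pm[\iota_m,\iota_m]$ \cite{JW}. This image is, up to sign, the Hopf construction on $\mu(\hat x,r_{e_1}\hat y)$, which differs from the Hopf construction on $\mu$ by a reflection of the source. So our polynomial map represents $\pm[\iota_m,\iota_m]$.
\end{proof}

\begin{cor}\label{cor:torsion}
Assume $n\geq m\geq2$. The polynomial classes in $\pi_n(S^m)$ contain a subgroup of finite index, unless $n=2m-1$ and $m$ is even but not a power of $2$. In that case the group is infinite and only zero is polynomial.
\end{cor}

\begin{proof}
By \cite{Serre}, there is nothing to prove unless $n=m$, or $n=2m-1$ with $m$ even. In the first case every class is polynomial, by \cite[Theorem 1]{Wood} and \cite[Theorem 1.1]{QT}. In the second case $[\iota_m,\iota_m]$ generates an infinite subgroup of finite index, and we apply Theorem~\ref{thm:hopf} and \cite[Theorem 2]{Wood}.
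\end{proof}

\subsection{Suspensions and the image of $J$}
\begin{theorem}\label{thm:suspension}
Suppose $f:S^d\to S^k$ is given by homogeneous polynomials of a common even degree $e$. Suppose $j\geq1$, the pair $(d+j,k+j)$ is admissible, and $k+j\geq4$. If $j$ is even or $k$ is odd, then the $j$-fold suspension of $f$ is homotopic to a polynomial map.
\end{theorem}

\begin{proof}
We may assume $e\geq2$. Use the splitting $\R^{d+1}\oplus\R^j$, so that $|f(x)|^2=t^e$ and $|y|^2=1-t$. We look for
\[
\varphi=(b\,f(x),\ c\,y),\qquad|b|^2t^e+|c|^2(1-t)=1,
\]
where $b$ and $c$ are rational functions of $t$ without real poles.

Suppose first that $j$ is even. Put $\tau=t^{e+1}$ and $\kappa=\tau(1+\tau)/(1+\tau^2)$, and let $b=\kappa/t^{e/2}$. Then
\[
1-b^2t^e=(1-t)\,\frac{(1+t+\dots+t^e)(1+\tau+2\tau^2)}{(1+\tau^2)^2}.
\]
The fraction is positive on $\R$, so it equals $|c|^2$ for some $c\in\C(t)$ without real zeros or poles. Theorem~\ref{thm:removal} applies to the vectors $(f,0)$, $(0,y)$ and $(0,Iy)$.

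Suppose next that $k$ is odd. Let $T$ be the Taylor polynomial of $(1-t)^{-1/2}$ of degree $e-1$. It is positive on $[0,1]$, and $(1-t)T^2=1-t^eR$ with $\deg R\leq e-1$. Put $S=1+Ct^e(1+t^2)^e$ and $c=T/S$, for a constant $C>0$. Then
\[
1-(1-t)c^2=t^e\,\frac{R+2C(1+t^2)^e+C^2t^e(1+t^2)^{2e}}{S^2}.
\]
For large $C$ the fraction is positive on $\R$, so it equals $|b|^2$ for some $b\in\C(t)$ without real zeros or poles. Theorem~\ref{thm:removal} applies to the vectors $(0,y)$, $(f,0)$ and $(If,0)$.

In both cases $\varphi$ is homotopic to a polynomial map. On real points it has the form
\[
\varphi=\bigl(\sqrt{\sigma}\,e^{i\theta}f(\hat x),\ \sqrt{1-\sigma}\,e^{i\theta'}\hat y\bigr).
\]
Here $\sigma,\theta,\theta'$ are continuous functions of $t\in[0,1]$, with $\sigma(0)=0$ and $\sigma(1)=1$, and the phase is zero on the block where no complex structure was used. Deform the phases linearly to $0$ and $\sigma$ linearly to $t$. This gives a homotopy to the join of $f$ with the identity of $S^{j-1}$, which is the $j$-fold suspension of $f$.
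\end{proof}

For $r\geq1$, let $M(r)$ be the least dimension of a non-zero real module over the Clifford algebra with $r$ generators of square $-1$. Thus $M(r)=2,4,4,8,8,8,8,16$ for $r=1,\dots,8$, and $M(r+8)=16M(r)$.

\begin{cor}\label{cor:J}
Assume $m$ is even and $m\geq\max(M(r),r+2)$. If $(m+r,m)$ is admissible, then every element of the image of $J$ in $\pi_{m+r}(S^m)$ has a polynomial representative. Otherwise no non-zero element does.
\end{cor}

\begin{proof}
Put $M=M(r)$. Clifford multiplication is a bilinear map $\R^{r+1}\times\R^M\to\R^M$ with $|x\cdot y|=|x||y|$. The associated map $S^r\to\SO(M)$ represents a generator of $\pi_r(\SO)$ \cite[Theorem 11.5]{ABS}. Its Hopf construction is the quadratic map
\[
f(x,y)=(|y|^2-|x|^2,\ 2x\cdot y):S^{M+r}\longrightarrow S^M.
\]
The $(m-M)$-fold suspension of $f$ therefore generates the image of $J$. If $(m+r,m)$ is admissible, this suspension is polynomial: trivially if $m=M$, and by Theorem~\ref{thm:suspension} if $m>M$. We obtain its multiples by precomposing with polynomial self-maps of $S^{m+r}$ \cite{Wood,QT}. The last assertion is Wood's theorem.
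\end{proof}

\subsection{Complements}
The representatives constructed above are not isolated. The following statement extends \cite[Theorem 1.3]{QT}, which treats self-maps of even-dimensional spheres. The proof follows theirs, with Proposition~\ref{prop:adjoint} as the new input.

\begin{proposition}
Assume $(n,m)$ is admissible and $m\geq4$. Every smooth map $S^n\to S^m$ that is homotopic to a polynomial map is a $C^\infty$ limit of polynomial maps.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the closure of $G(A)$ in $C^\infty(S^n,\SO(m+1))$. Let $\mathfrak l$ be the set of $\xi\in C^\infty(S^n,\g)$ such that $\exp(\theta\xi)\in\mathcal G$ for all $\theta\in\R$. By the Lie product formula, $\mathfrak l$ is a closed linear subspace. It contains $\g$ and is stable under $\Ad G(A)$. By Proposition~\ref{prop:adjoint} it contains $\g\otimes A$, and hence all of $C^\infty(S^n,\g)$. Thus $\mathcal G$ contains every null-homotopic smooth rotation.

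If $\psi$ is homotopic to a polynomial map $\varphi$, then homotopy lifting for $\SO(m+1)\to S^m$ gives $\psi=g\varphi$ with $g$ such a rotation. We conclude by approximating $g$ by elements of $G(A)$.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{ABH26}

\bibitem[Ada60]{Adams} J.~F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. (2) 72 (1960), 20--104.

\bibitem[ABH26]{ABH} A.~Asok, T.~Bachmann and M.~J. Hopkins, \emph{Algebraic vs. analytic: a survey}, arXiv:2607.26190.

\bibitem[ABS64]{ABS} M.~F. Atiyah, R.~Bott and A.~Shapiro, \emph{Clifford modules}, Topology 3 (1964), suppl.~1, 3--38.

\bibitem[Bak91]{Bak} A.~Bak, \emph{Nonabelian $K$-theory: the nilpotent class of $K_1$ and general stability}, $K$-Theory 4 (1991), 363--397.

\bibitem[Ban24]{Banecki} J.~Banecki, \emph{Algebraic homotopy classes}, J. Math. Pures Appl. 187 (2024); arXiv:2402.05205.

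\bibitem[Bau67]{Baum} P.~F. Baum, \emph{Quadratic maps and stable homotopy groups of spheres}, Illinois J. Math. 11 (1967), 586--595.

\bibitem[BK22]{BK} J.~Bochnak and W.~Kucharz, \emph{On approximation of maps into real algebraic homogeneous spaces}, J. Math. Pures Appl. 161 (2022), 111--134.

\bibitem[CL22]{CL} M.~Ceki\'c and T.~Lefeuvre, \emph{Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, arXiv:2209.11109.

\bibitem[JW54]{JW} I.~M. James and J.~H.~C. Whitehead, \emph{The homotopy theory of sphere bundles over spheres, I}, Proc. London Math. Soc. (3) 4 (1954), 196--218.

\bibitem[Pfi65]{Pfister} A.~Pfister, \emph{Zur Darstellung von $-1$ als Summe von Quadraten in einem K\"orper}, J. London Math. Soc. 40 (1965), 159--165.

\bibitem[PR94]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PS86]{PS} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford University Press, 1986.

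\bibitem[QT26]{QT} C.~Qian and Z.~Tang, \emph{The Wood problem on polynomial maps from a sphere to itself}, arXiv:2612.42817.

\bibitem[Ser51]{Serre} J.-P. Serre, \emph{Homologie singuli\`ere des espaces fibr\'es. Applications}, Ann. of Math. (2) 54 (1951), 425--505.

\bibitem[Ste51]{Steenrod} N.~E. Steenrod, \emph{The topology of fibre bundles}, Princeton University Press, 1951.

\bibitem[SE62]{SE} N.~E. Steenrod and D.~B.~A. Epstein, \emph{Cohomology operations}, Annals of Mathematics Studies 50, Princeton University Press, 1962.

\bibitem[Tur07]{Turiel} F.-J. Turiel, \emph{Polynomial maps and even dimensional spheres}, Proc. Amer. Math. Soc. 135 (2007), 2665--2667.

\bibitem[Woo68]{Wood} R.~Wood, \emph{Polynomial maps from spheres to spheres}, Invent. Math. 5 (1968), 163--168.

\bibitem[Yiu94]{Yiu} P.~Yiu, \emph{Quadratic forms between Euclidean spheres}, Manuscripta Math. 83 (1994), 171--181.

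\end{thebibliography}
\end{footnotesize}
\end{document}
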